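# Approximate homomorphisms in the rank metric: Point estimation and linear bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stability problems ask whether a map that nearly satisfies an equation is near an exact solution. Kazhdan and Ziegler posed this problem for matrix-valued maps on abelian groups, with errors measured by rank. They solved it for vector spaces over finite fields and asked about the integers. We show that if $f(x+y)-f(x)-f(y)$ always has rank at most $r$, then $f$ is everywhere within rank $Cr$ of a homomorphism, where $C$ is an absolute constant. This holds for every finitely generated abelian group over every field, and for every abelian group over a finite field. It answers their question, and the dependence on $r$ is optimal. The proof transfers a decision theoretic method for summarizing random partitions to random subspaces.

## 1 Introduction

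Approximate solutions of the equation $f(x+y)=f(x)+f(y)$ arise in analysis, additive combinatorics and property testing. When errors are small in norm, Hyers (1941) showed that an exact solution lies nearby. When errors are rare, the same conclusion is due to Blum, Luby and Rubinfeld (1993). In both settings one can regard the differences $f(x+y)-f(y)$ as noisy observations of the correct value at $x$, and summarize them by a mean or a mode.

Kazhdan and Ziegler (2018) considered errors of low rank. Let $\Gamma$ be an abelian group, and let $V,W$ be vector spaces over a field $k$. For $f:\Gamma\to\mathrm{Hom}(V,W)$, write
$$\delta f(x,y)=f(x+y)-f(x)-f(y),$$
and suppose that $\operatorname{rk}\delta f(x,y)\le r$ for all $x,y$. Two questions arise: 1) Is $f$ within bounded rank of a homomorphism, whatever the dimensions of $V$ and $W$? 2) If so, how does the bound depend on $r$?

Kazhdan and Ziegler answered the first question when $k$ is finite and $\Gamma$ is a vector space over $k$, using the inverse theorem for the Gowers norms. Quantitative inverse theorems have since been proved (Gowers and Milićević (2017), Milićević (2024)), but we know of no linear bound obtained in this way.

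They also asked about $\Gamma=\mathbb Z$ and $k=\mathbb C$. Draisma et al. (2024) treated diagonal matrices, with the bound $28r$. Seynnaeve, Tairi and Vargas (2023) treated symmetric matrices with $r=1$. To our knowledge, the general question has remained open. Neither classical summary applies to it: an average of matrices of low rank can have full rank, and the observations may all be distinct.

Wade and Ghahramani (2018) met a similar obstacle in Bayesian cluster analysis, where a sampler may never visit the same partition twice. Their summary minimizes the expected variation of information, a loss aligned with the lattice of partitions, and they search for it by moving through that lattice. We apply this idea to the lattice of subspaces. No upward move improves an optimal estimate of a random subspace. Consequently, what the estimate leaves unexplained almost misses every fixed subspace. This is what allows us to discard the noise in an observation without losing the signal.

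In this paper, we prove that $f$ is everywhere within rank $2\cdot10^6\,r$ of a homomorphism, for every finitely generated $\Gamma$ and every field. This answers both questions, and it includes the case of $\mathbb Z$ and $\mathbb C$. Over a finite field $\Gamma$ may be any abelian group, so the theorem of Kazhdan and Ziegler on matrix-valued maps holds with a linear bound. For finite groups we also prove an average-case version.

Section 2 fixes notation and reviews point estimation on a lattice. Section 3 develops the loss function for subspaces, and Section 4 uses it to halve the defect of an approximate homomorphism. The main theorems are in Section 5, followed by examples in Section 6. All proofs are given in the Supplementary Material.

## 2 Review

### 2.1 Rank modulo subspaces

We identify maps $T:V\to W$ of finite rank with elements of $W\otimes V^*$. The column space $\operatorname{col}T\subseteq W$ and the row space $\operatorname{row}T\subseteq V^*$ are the images of $T$ and of its transpose.

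For finite-dimensional subspaces $P\subseteq W$ and $Q\subseteq V^*$, let $\operatorname{rk}_{P,Q}T$ be the rank of the image of $T$ in $(W/P)\otimes(V^*/Q)$. Equivalently, it is the rank of the induced map $Q^\perp\to W/P$. This quantity is subadditive in $T$ and non-increasing in $P$ and $Q$. It vanishes if $\operatorname{col}T\subseteq P$ or $\operatorname{row}T\subseteq Q$.

All probability spaces below are finite, and all outcomes have positive probability.

### 2.2 Point estimation on a lattice

The variation of information (Meilă (2007)) between two partitions is
$$\mathrm{VI}(\mathbf c,\hat{\mathbf c})=2\mathrm H(\mathbf c\wedge\hat{\mathbf c})-\mathrm H(\mathbf c)-\mathrm H(\hat{\mathbf c}),$$
where $\mathrm H$ is entropy and $\wedge$ is common refinement. It is additive along chains, and the distance between two partitions is the sum of their distances to the meet. Wade and Ghahramani call these properties vertical and horizontal alignment.

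Suppose for a moment that $V$ is finite. A subspace $X\subseteq V^*$ partitions $V$ into the cosets of $X^\perp$. In units of $\log|k|$, the variation of information between two such partitions is
$$d(X,Z)=\dim X/(X\cap Z)+\dim Z/(X\cap Z).$$
This formula makes sense over every field. The rank of $T-T'$ is half the distance between the graphs of $T$ and $T'$.

## 3 A loss function on the lattice of subspaces

The two terms of $d$ count the directions that an estimate misses and those that it includes needlessly. We weight them unequally, as Binder (1978) did for his loss and Dahl, Johnson and Müller (2022) did for the variation of information.

**Definition 3.1.** For $0<\eta<1$ and finite-dimensional subspaces $X,Z$ of a vector space, let
$$L_\eta(X,Z)=(1-\eta)\dim X/(X\cap Z)+\eta\dim Z/(X\cap Z).$$
An *optimal estimate* of a random subspace $X$ is a subspace $Z$ that minimizes $\mathbb E\,L_\eta(X,Z)$.

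**Property 3.2.** *An optimal estimate $Z$ exists and satisfies $\dim Z\le\eta^{-1}\mathbb E\dim X$. For every fixed finite-dimensional subspace $Y$,*
$$\mathbb E\dim\big((Y+Z)\cap(X+Z)\big)/Z\le\eta\dim Y.$$

Extremal subspaces of this kind are familiar from Harder–Narasimhan filtrations. A related problem on almost invariant subspaces is studied by Kazhdan and Polishchuk (2021).

The next property describes how rank changes as we move up the two lattices.

**Property 3.3.** *Let $T$ have finite rank, and let $P\subseteq P'$ and $Q\subseteq Q'$.*

*(a)* $\operatorname{rk}_{P',Q}T+\operatorname{rk}_{P,Q'}T\le\operatorname{rk}_{P,Q}T+\operatorname{rk}_{P',Q'}T.$

*(b)* $\operatorname{rk}_{P,Q}T\le\operatorname{rk}_{P',Q'}T+\dim\big((\operatorname{col}T+P)\cap P'\big)/P+\dim\big((\operatorname{row}T+Q)\cap Q'\big)/Q.$

*(c) For any finite-dimensional $P_1\subseteq W$ and $Q_1\subseteq V^*$, there is $T_0\in P_1\otimes Q_1$ with $\operatorname{rk}T_0\le\operatorname{rk}T$ and*
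$$\operatorname{rk}_{P,Q}(T-T_0)\le\operatorname{rk}_{P+P_1,Q}T+\operatorname{rk}_{P,Q+Q_1}T.$$

## 4 Point estimation of the error

Our correction procedure is randomized, so we allow its input to be random as well.

**Definition 4.1.** A random map $F:\Gamma\to\mathrm{Hom}(V,W)$ has *defect at most $r$ on* $S\subseteq\Gamma$ if $\mathbb E\operatorname{rk}\delta F(x,y)\le r$ for all $x,y\in S$.

Fix a finite set $S\subseteq\Gamma$ containing $0$, and put
$$\theta=10^{-5},\qquad\eta=1/1500,\qquad\varepsilon=\big((1+\theta)/2\big)^8.$$
List the elements of $S+S$ as $s_1,\dots,s_p$. Let $\mu$ be the law of $\sum_i a_is_i$, with the $a_i$ independent and uniform on $\{1,\dots,10^5\}$. Translation by any element of $S+S$ changes $\mu$ by at most $\theta$ in total variation.

Let $S'$ be the set of sums of four elements of $\pm(S\cup\operatorname{supp}\mu)$. It is finite and contains $S$. In this section, $F$ has defect at most $r$ on $S'$ and $c=\delta F$. Every argument at which we evaluate $c$ lies in $S'$.

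We first estimate the directions in which $F(z)$ is wrong. Define
$$P_l(z)=\operatorname{col}c(z,l)+\operatorname{col}c(z-l,l),\qquad Q_l(z)=\operatorname{row}c(z,l)+\operatorname{row}c(z-l,l).$$
Draw $l_1,\dots,l_8$ from $\mu$, independently of each other and of $F$, and put
$$P(z)=\sum_{j=1}^8P_{l_j}(z),\qquad Q(z)=\sum_{j=1}^8Q_{l_j}(z).$$
Each of these has expected dimension at most $16r$.

**Property 4.2.** *For $x\in S+S$ and $y\in\operatorname{supp}\mu$,*
$$\mathbb E\operatorname{rk}_{P(x)+P(y),\,Q(x+y)}c(x,y)\le\varepsilon r,\qquad \mathbb E\operatorname{rk}_{P(y),\,Q(x)+Q(x+y)}c(x,y)\le\varepsilon r.$$

By Property 3.3(c), we can therefore choose $b_y(x)\in P(x)\otimes Q(x)$, of rank at most $\operatorname{rk}c(x,y)$, such that $e_y(x)=c(x,y)-b_y(x)$ satisfies
$$\mathbb E\operatorname{rk}_{P(y),\,Q(x+y)}e_y(x)\le2\varepsilon r.\tag{1}$$
The corrected value at $x$ is
$$g_y(x)=F(x)+b_y(x)=F(x+y)-F(y)-e_y(x).\tag{2}$$
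Thus we ignore the error at $y$ through its columns, and the error at $x+y$ through its rows. Section 6.1 shows why the two sides must be mixed.

Next, we estimate the directions that are ignored too often. For $\mathbf y=(y_1,y_2,y_3)$, define
$$\begin{aligned}h(\mathbf y)&=F(y_3)-F(y_1)-F(y_2)-F(y_3-y_1-y_2)\\&=c(y_1,y_2)+c(y_1+y_2,\,y_3-y_1-y_2),\end{aligned}$$
and
$$X(\mathbf y)=\operatorname{col}h(\mathbf y)+\sum_{i=1}^3P(y_i),\qquad X'(\mathbf y)=\operatorname{row}h(\mathbf y)+\sum_{i=1}^3Q(y_i).$$
Conditionally on $F,l_1,\dots,l_8$, let $Z$ and $Z'$ be optimal estimates of $X(\mathbf y)$ and $X'(\mathbf y)$ under $L_\eta$, for $\mathbf y\sim\mu^3$.

Let $\pi$ be a projection of $W$ with kernel $Z$, and let $\sigma$ be a projection of $V$ onto $Z'^\perp$. Define
$$G_y(x)=\pi\,g_y(x)\,\sigma\quad\text{for }x\in S+S,$$
and set $G_y(x)=F(x)$ elsewhere. Below, the variables $y$ and $y_i$ have law $\mu$ and are independent of each other and of $F,l_1,\dots,l_8$.

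**Property 4.3.** *For $x_1,x_2\in S$,*
$$\mathbb E\operatorname{rk}\big(G_{y_3}(x_1+x_2)-G_{y_1}(x_1)-G_{y_2}(x_2)\big)\le r/10.$$

**Property 4.4.** *The random map $G=G_y$ has defect at most $r/2$ on $S$, and*
$$\mathbb E\operatorname{rk}\big(G(x)-F(x)\big)\le150001\,r\quad\text{for all }x\in S.$$

## 5 Linear bounds

Repeating the correction produces a geometric series, as in the theorem of Kazhdan (1982) on approximate unitary representations.

**Property 5.1.** *Let $\Gamma$ be finitely generated, let $S_0\subseteq\Gamma$ be finite, and let $F$ have defect at most $r$ on $\Gamma$. There is a random map $G$ such that:*

- *$\mathbb E\operatorname{rk}(G(x)-F(x))\le300002\,r$ for all $x\in S_0$;*
- *with probability at least $0.99$, the map $G$ agrees on $S_0$ with a homomorphism.*

The homomorphism may depend on $S_0$. The following property removes this dependence. The argument behind it, which uses multiplicities, is known; see Cohen and Moshkovitz (2022).

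**Property 5.2.** *For $M_1,\dots,M_d\in\mathrm{Hom}(V,W)$, $a\in k^d$, and $t$ uniform on $\{0,1\}^d$,*
$$\operatorname{rk}\sum_ia_iM_i\le2\,\mathbb E\operatorname{rk}\sum_it_iM_i.$$

We can now state the main results, with $C=2\cdot10^6$.

**Theorem 5.3.** *Let $\Gamma$ be an abelian group and let $V,W$ be vector spaces over a field $k$. Assume that $\Gamma$ is finitely generated or that $k$ is finite. If $f:\Gamma\to\mathrm{Hom}(V,W)$ satisfies*
$$\operatorname{rk}\big(f(x+y)-f(x)-f(y)\big)\le r\quad\text{for all }x,y\in\Gamma,$$
*then there is a homomorphism $\chi:\Gamma\to\mathrm{Hom}(V,W)$ such that*
$$\operatorname{rk}\big(f(x)-\chi(x)\big)\le Cr\quad\text{for all }x\in\Gamma.$$

For $\Gamma=\mathbb Z$ we have $\chi(x)=x\chi(1)$. Hence, over any field,
$$\operatorname{rk}\big(f(x)-xf(1)\big)\le2Cr\quad\text{for all }x\in\mathbb Z.$$
This answers the question of Kazhdan and Ziegler.

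**Theorem 5.4.** *Let $\Gamma$ be a finite abelian group and $k$ any field. For every $f:\Gamma\to\mathrm{Hom}(V,W)$ there is a homomorphism $\chi$ such that, for independent uniform $x,y\in\Gamma$,*
$$\mathbb E\operatorname{rk}\big(f(x)-\chi(x)\big)\le C\,\mathbb E\operatorname{rk}\delta f(x,y).$$

For $1\times1$ matrices, this is the Blum–Luby–Rubinfeld theorem with a larger constant.

## 6 Examples

### 6.1 Abelian examples

A constant map whose value has rank $r$ has defect $r$. At $x=0$ it is at distance $r$ from every homomorphism. The order of growth in Theorem 5.3 is therefore optimal.

Now let $\Gamma=\mathbb Z^n$ and $f(x)=\chi(x)+xx^{\mathsf T}$, where $\chi$ is a homomorphism into $k^{n\times n}$. Then $\delta f(x,y)=xy^{\mathsf T}+yx^{\mathsf T}$, and the error at $z$ has column and row space spanned by $z$. Suppose that $x$ and $y$ are linearly independent in $k^n$.

If we ignore the columns of both $y$ and $x+y$, we also ignore the column of $x$, and we learn nothing about the error there. If we ignore the column of $y$ and the row of $x+y$, then $\delta f(x,y)$ becomes $-xx^{\mathsf T}$. This is exactly the required correction.

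### 6.2 A nilpotent example

Let $k$ be finite and $n$ even. Give $k^n\times k^{n\times n}$ the group law
$$(a,T)(a',T')=(a+a',\,T+T'+aa'^{\mathsf T}).$$
The map $f(a,T)=T$ has defect at most one. The commutator subgroup contains every $(0,\,aa'^{\mathsf T}-a'a^{\mathsf T})$, so it contains an element $(0,T)$ with $T$ invertible. Every homomorphism into the additive group of matrices vanishes there, so $f$ is at distance $n$ from all of them.

Commutativity in Theorem 5.3 therefore cannot be weakened, even to finite nilpotent groups of class two.

## 7 Discussion

Matrices with errors of low rank have no useful mean or mode, but the subspaces that carry the errors can be estimated with a loss aligned with their lattice. We have shown that this is enough to correct an approximate homomorphism, at a cost linear in its defect. The argument uses no inverse theorem and does not depend on the field.

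Several problems remain. We have not optimized $C$, and the best constant is presumably far smaller. When $k$ is infinite and $\Gamma$ is not finitely generated, Theorem 5.3 applies to each finitely generated subgroup, but we have not shown that the resulting homomorphisms can be combined. It would also be interesting to treat approximate representations, where $f(xy)-f(x)f(y)$ has low rank, and the higher-degree problems of Kazhdan and Ziegler.

## Supplementary Material: Properties and Proofs

*Proof of Property 3.2.* We have
$$\mathbb E L_\eta(X,Z)=(1-\eta)\mathbb E\dim X+\eta\dim Z-\mathbb E\dim(X\cap Z).$$
A subspace that does at least as well as $0$ satisfies $\eta\dim Z\le\mathbb E\dim X$. The expected loss takes finitely many values on such subspaces, so a minimizer exists and obeys the dimension bound.

Comparing $Z$ with $Y+Z$ gives
$$\mathbb E\big[\dim(X\cap(Y+Z))-\dim(X\cap Z)\big]\le\eta\dim Y.$$
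By the modular law, $(Y+Z)\cap(X+Z)=(X\cap(Y+Z))+Z$. The quantity in brackets is therefore the dimension of this space modulo $Z$. ∎

*Proof of Property 3.3.* Let $\bar T$ be the image of $T$ in $(W/P)\otimes(V^*/Q)$.

(a) This is the Frobenius inequality $\operatorname{rk}A\bar T+\operatorname{rk}\bar TB\le\operatorname{rk}\bar T+\operatorname{rk}A\bar TB$. Here $A:W/P\to W/P'$ is the quotient map and $B:Q'^\perp\to Q^\perp$ is the inclusion.

(b) Passing from $P$ to $P'$ lowers the rank by $\dim(\operatorname{col}\bar T\cap P'/P)$, and $\operatorname{col}\bar T\subseteq(\operatorname{col}T+P)/P$. The resulting tensor has row space inside $(\operatorname{row}T+Q)/Q$. The same argument then applies to the passage from $Q$ to $Q'$.

(c) Let $\alpha$ project $W/P$ onto the image of $P_1$, and let $\beta$ project $V^*/Q$ onto the image of $Q_1$. Then
$$\bar T-(\alpha\otimes\beta)\bar T=((1-\alpha)\otimes1)\bar T+(\alpha\otimes(1-\beta))\bar T.$$
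The terms on the right have ranks at most $\operatorname{rk}_{P+P_1,Q}T$ and $\operatorname{rk}_{P,Q+Q_1}T$. The tensor $(\alpha\otimes\beta)\bar T$ is a sum of at most $\operatorname{rk}T$ simple tensors with factors in the images of $P_1$ and $Q_1$. Lifting these factors gives $T_0$. ∎

*Proof of Property 4.2.* Condition on $F$, and put $T=c(x,y)$ and $s=x+y$. The function $c$ is symmetric, and expanding its definition gives
$$T=c(x+l,y-l)+c(x,l)-c(y-l,l),\tag{3}$$
$$T=c(x+l,y)+c(x,l)-c(s,l).\tag{4}$$

For the first inequality, fix $l_1,\dots,l_j$ with $0\le j<8$, and let
$$A=\sum_{i\le j}\big(P_{l_i}(x)+P_{l_i}(y)\big),\qquad B=\sum_{i\le j}Q_{l_i}(s),\qquad\rho_j=\operatorname{rk}_{A,B}T.$$
Define
$$\alpha(l)=\operatorname{rk}_{A+P_l(x)+P_l(y),\,B}T,\qquad\beta(l)=\operatorname{rk}_{A,\,B+Q_l(s)}T.$$
The last two terms of (3) have columns in $P_l(x)+P_l(y)$. The first term equals $c(s-l',l')$ with $l'=x+l$, so its rows lie in $Q_{x+l}(s)$. Hence $T$ vanishes modulo this pair of subspaces, and Property 3.3(a) gives
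$$\alpha(l)+\beta(x+l)\le\rho_j.$$

Since $0\le\beta\le\rho_j$, and translation by $x$ changes $\mu$ by at most $\theta$,
$$\mathbb E_{l\sim\mu}\big[\alpha(l)+\beta(l)\big]\le(1+\theta)\rho_j.$$
The next sample $l_{j+1}$ enlarges both $A$ and $B$, so $\rho_{j+1}\le\min\{\alpha(l_{j+1}),\beta(l_{j+1})\}$. Its conditional expectation is therefore at most $(1+\theta)\rho_j/2$. After eight steps, $\mathbb E\rho_8\le\varepsilon\operatorname{rk}T$. Averaging over $F$ proves the first inequality.

For the second, take
$$A=\sum_{i\le j}P_{l_i}(y),\qquad B=\sum_{i\le j}\big(Q_{l_i}(x)+Q_{l_i}(s)\big),$$
with $\alpha(l)=\operatorname{rk}_{A+P_l(y),B}T$ and $\beta(l)=\operatorname{rk}_{A,B+Q_l(x)+Q_l(s)}T$. The first term of (4) has columns in $P_{x+l}(y)$. The other two have rows in $Q_l(x)+Q_l(s)$. Thus $\alpha(x+l)+\beta(l)\le\rho_j$, and the same argument applies. ∎

*Proof of Property 4.3.* Put $x_3=x_1+x_2$, $u_i=x_i+y_i$ and $\mathbf u=(u_1,u_2,u_3)$. Let
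$$D=g_{y_3}(x_3)-g_{y_1}(x_1)-g_{y_2}(x_2).$$
The rank to be bounded is $\operatorname{rk}(\pi D\sigma)=\operatorname{rk}_{Z,Z'}D$. We use the two expressions in (2) in turn.

The first expression gives
$$D=c(x_1,x_2)+b_{y_3}(x_3)-b_{y_1}(x_1)-b_{y_2}(x_2).$$
Hence $\operatorname{col}D\subseteq Y$ and $\operatorname{row}D\subseteq Y'$, where
$$Y=\operatorname{col}c(x_1,x_2)+\sum_{i=1}^3P(x_i),\qquad Y'=\operatorname{row}c(x_1,x_2)+\sum_{i=1}^3Q(x_i).$$
These spaces do not depend on $\mathbf y$, and each has expected dimension at most $49r$.

By commutativity, $u_3-u_1-u_2=y_3-y_1-y_2$. The second expression therefore gives
$$D=h(\mathbf u)-h(\mathbf y)-e_{y_3}(x_3)+e_{y_1}(x_1)+e_{y_2}(x_2).$$
Now $X(\mathbf y)$ contains $\operatorname{col}h(\mathbf y)$ and each $P(y_i)$. Likewise, $X'(\mathbf u)$ contains $\operatorname{row}h(\mathbf u)$ and each $Q(u_i)$. By (1),
$$\mathbb E\operatorname{rk}_{Z+X(\mathbf y),\,Z'+X'(\mathbf u)}D\le6\varepsilon r.\tag{5}$$

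Property 3.3(b) shows that $\operatorname{rk}_{Z,Z'}D$ exceeds the rank in (5) by at most
$$\dim\big((Y+Z)\cap(X(\mathbf y)+Z)\big)/Z+\dim\big((Y'+Z')\cap(X'(\mathbf u)+Z')\big)/Z'.$$
Condition on $F,l_1,\dots,l_8$. By Property 3.2, the first term has expectation at most $\eta\dim Y$. The second term is at most $\dim Y'$, and the law of $\mathbf u$ is within $3\theta$ of $\mu^3$ in total variation. By Property 3.2 again, its expectation is at most $(\eta+3\theta)\dim Y'$. Altogether,
$$\mathbb E\operatorname{rk}_{Z,Z'}D\le\big(6\varepsilon+49(2\eta+3\theta)\big)r\le0.091\,r.$$
This is at most $r/10$. ∎

*Proof of Property 4.4.* Let $x\in S$. Apply Property 4.3 twice to the pair $(x,0)$, with the same $y_2,y_3$ but with two independent variables $y,y'$ in the role of $y_1$. Subtracting gives
$$\mathbb E\operatorname{rk}\big(G_y(x)-G_{y'}(x)\big)\le r/5.$$
For $x_1,x_2\in S$, write
$$\begin{aligned}\delta G_y(x_1,x_2)={}&\big[G_y(x_1+x_2)-G_{y_1}(x_1)-G_{y_2}(x_2)\big]\\&+\big[G_{y_1}(x_1)-G_y(x_1)\big]+\big[G_{y_2}(x_2)-G_y(x_2)\big].\end{aligned}$$
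Its expected rank is at most $r/10+r/5+r/5=r/2$.

Both $X(\mathbf y)$ and $X'(\mathbf y)$ have expected dimension at most $2r+48r=50r$. By Property 3.2, each of $Z,Z'$ has expected dimension at most $75000r$. Finally,
$$\operatorname{rk}\big(G_y(x)-F(x)\big)\le\operatorname{rk}b_y(x)+\dim Z+\dim Z',$$
and $\mathbb E\operatorname{rk}b_y(x)\le r$. ∎

*Proof of Property 5.1.* Write $\Gamma$ as a direct sum of cyclic groups with generators $\gamma_1,\dots,\gamma_d$. Let
$$S=\Big\{\sum_ia_i\gamma_i:|a_i|\le N\Big\},$$
where $N\ge1$ is at least every finite order of a generator and is large enough that $S_0\subseteq S$.

Suppose that $\delta G$ vanishes on $S\times S$. By induction, $G(\sum_i a_i\gamma_i)=\sum_i a_iG(\gamma_i)$ whenever all $|a_i|\le N$. In particular, $nG(\gamma_i)=0$ if $\gamma_i$ has finite order $n$. So $G$ agrees on $S$ with a homomorphism.

Choose $m$ with $|S|^2r2^{-m}\le0.01$. Put $S^{(0)}=S$ and $S^{(j+1)}=(S^{(j)})'$, in the notation of Section 4. Starting from $F$, apply Property 4.4 to the sets $S^{(m-1)},\dots,S^{(0)}$ in this order, with fresh randomness each time.

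The final map $G$ has defect at most $r2^{-m}$ on $S$. Its expected distance from $F$ at each point of $S$ is at most
$$150001\,(r+r/2+\cdots)=300002\,r.$$
Ranks are integers, so a union bound shows that $\delta G$ vanishes on $S\times S$ with probability at least $0.99$. ∎

*Proof of Property 5.2.* We use the following result of Dvir, Kopparty, Saraf and Sudan (2013). If $p\in k[t_1,\dots,t_d]$ is nonzero and $A\subseteq k$ is finite, then the multiplicities of vanishing of $p$ at the points of $A^d$ sum to at most $|A|^{d-1}\deg p$.

Let $\rho$ be an integer with $1\le\rho\le\operatorname{rk}\sum_i a_iM_i$. Composing with suitable maps $k^\rho\to V$ and $W\to k^\rho$ gives $\rho\times\rho$ matrices $N_i$ with $\sum_i a_iN_i$ invertible. Thus $p(t)=\det\sum_i t_iN_i$ is nonzero and has degree at most $\rho$.

If $\sum_i t_iN_i$ has rank $\rho-m$ at a point, then constant row operations make $m$ of its rows vanish there. So $p$ has multiplicity at least $m$ at that point. Taking $A=\{0,1\}$ gives
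$$\mathbb E\Big[\rho-\operatorname{rk}\sum_i t_iN_i\Big]\le\rho/2.$$
Since $\operatorname{rk}\sum_i t_iN_i\le\operatorname{rk}\sum_i t_iM_i$, the result follows. ∎

*Proof of Theorem 5.3.* First let $\Gamma$ be generated by $\gamma_1,\dots,\gamma_d$, and put $C_1=310000$. Let $\nu$ be any finitely supported distribution on $\Gamma$. Apply Property 5.1 with $F=f$ and $S_0=\operatorname{supp}\nu$. Since $300002/0.99\le C_1$, some outcome in the event of probability at least $0.99$ yields a homomorphism $\chi_\nu$ with
$$\mathbb E_{z\sim\nu}\operatorname{rk}\big(f(z)-\chi_\nu(z)\big)\le C_1r.$$

Let $\nu_0$ be the law of $\sum_i t_i\gamma_i$ for uniform $t\in\{0,1\}^d$, and set $\chi=\chi_{\nu_0}$. Given $x\in\Gamma$, let $\nu$ be the equal mixture of $\nu_0$ and the point mass at $x$. Put
$$a=\mathbb E_{z\sim\nu_0}\operatorname{rk}\big(f(z)-\chi_\nu(z)\big),\qquad b=\operatorname{rk}\big(f(x)-\chi_\nu(x)\big),$$
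so that $a+b\le2C_1r$.

The homomorphism $M=\chi_\nu-\chi$ has expected rank at most $a+C_1r$ under $\nu_0$. Property 5.2, with $M_i=M(\gamma_i)$, gives $\operatorname{rk}M(x)\le2(a+C_1r)$. Therefore
$$\operatorname{rk}\big(f(x)-\chi(x)\big)\le b+2a+2C_1r\le6C_1r\le Cr.$$

Now let $k$ be finite and $\Gamma$ arbitrary. For each finitely generated subgroup $H$, choose a homomorphism $\chi_H$ on $H$ as above. Take an ultrafilter $\mathcal U$ on these subgroups that contains $\{H:x\in H\}$ for every $x$. The ultrapower $W^{\mathcal U}$ is a $k$-vector space containing $W$, so there is a linear retraction $\kappa:W^{\mathcal U}\to W$. Define
$$\chi(x)v=\kappa\big([\chi_H(x)v]_H\big).$$
This is additive in $x$ and linear in $v$.

Fix $x$ and vectors $v_0,\dots,v_R\in V$, where $R=\lfloor Cr\rfloor$. For each $H$ containing $x$, the vectors $(f(x)-\chi_H(x))v_j$ satisfy a nontrivial linear relation. There are finitely many possible relations, so one of them holds for $\mathcal U$-almost all $H$. It then holds for the vectors $(f(x)-\chi(x))v_j$. Hence $\operatorname{rk}(f(x)-\chi(x))\le R$. ∎

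*Proof of Theorem 5.4.* Let $r=\mathbb E\operatorname{rk}\delta f(x,y)$, which we may assume is finite. Put $\Delta_y(x)=f(x+y)-f(y)$. For fixed $x$ and independent uniform $y,y'$,
$$\Delta_y(x)-\Delta_{y'}(x)=\delta f(x+y',\,y-y')-\delta f(y',\,y-y').$$
Both pairs of arguments are uniform on $\Gamma^2$, so this difference has expected rank at most $2r$.

Let $F=\Delta_y$ with $y$ uniform. Then $\delta F(x,x')=\Delta_{x+y}(x')-\Delta_y(x')$. Comparing both terms with $\Delta_{y'}(x')$, for an independent uniform $y'$, shows that $F$ has defect at most $4r$ on $\Gamma$. Also, $F(x)-f(x)=\delta f(x,y)$ has expected rank $r$ when $x$ is uniform.

Apply Property 5.1 with $S_0=\Gamma$. For uniform $x$, the resulting map satisfies
$$\mathbb E\operatorname{rk}\big(G(x)-f(x)\big)\le(4\cdot300002+1)\,r,$$
and $G$ is a homomorphism with probability at least $0.99$. Some outcome in this event has average distance at most $1200009\,r/0.99\le Cr$ from $f$. ∎
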